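\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[utf8]{inputenc}
\newcommand{\fr}{\mathfrak}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cL}{\mathcal L}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Cas}{\mathrm{Cas}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\EP}{\mathbf{EP}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Dirac operator and theta correspondence]{Euler-Poincaré characteristic, Dirac operator and theta correspondence for real orthogonal and symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

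\begin{abstract}
Let $(G,G')$ be a real orthogonal-symplectic dual pair of arbitrary size and signature, $G$ being the smaller member. We determine the theta lift of every irreducible Harish-Chandra module of $G$.

In the convergent range, which contains the tempered dual, we show that the higher theta lifts vanish and that the big theta lift is irreducible or zero. The theta lift is then an Euler-Poincaré characteristic, and we compute it with a Dirac operator in which the Weil representation replaces the spinors. This gives a closed formula for tempered modules, and a character formula in terms of Kazhdan-Lusztig multiplicities for the other convergent modules. An explicit rule on Langlands parameters reduces the general case to the convergent one.
\end{abstract}

\maketitle

\section{Introduction}

This paper proves real counterparts of several theorems on the $p$-adic theta correspondence, so we begin with the $p$-adic picture. Let $(G,G')$ be an orthogonal-symplectic dual pair with Weil representation $\omega$. For an irreducible representation $\pi$ of $G$, the big theta lift $\Theta(\pi)=(\omega\otimes\pi)_G$ has finite length. If it is not zero, it has a unique irreducible quotient $\theta(\pi)$.\footnote{We want covariant functors, so our $\theta(\pi)$ is what is usually called the lift of the contragredient $\pi^\vee$.} The two basic problems are to compute $\theta(\pi)$ and to decide when $\Theta(\pi)=\theta(\pi)$.

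Mui\'c \cite{Mu} studied both problems for discrete series. The first was solved by Atobe and Gan \cite{AG} for tempered $\pi$, and by Baki\'c and Hanzer \cite{BH} in general. For the second, see also \cite{CZ}. Adams, Prasad and Savin \cite{APS} proposed to consider the derived functors $\Theta_i$ and the Euler-Poincaré characteristic
\begin{equation}
\EP(\omega,\pi)=\sum_i(-1)^i\,[\Theta_i(\pi)],
\end{equation}
in the hope that a formula for it, together with a vanishing theorem, would give $\theta(\pi)$. These works rely on the exactness of Jacquet functors and on Kudla's filtration \cite{Ku}.

Over $\R$, the existence of $\theta(\pi)$ is a theorem of Howe \cite{Ho}. For orthogonal-symplectic pairs the lift is known when one member is compact \cite{KaV}, when the two members have almost the same size \cite{Mo,AB,Pa}, for sufficiently regular discrete series \cite{Li}, and for various special families. For unitary groups, tempered representations were treated by Atobe \cite{At} and Ichino \cite{Ic}. Loke and Ma \cite{LM} proved the irreducibility of $\Theta(\pi)$ for unitary $\pi$ in the stable range, apart from a boundary case. To our knowledge, for orthogonal-symplectic pairs of arbitrary size both problems were open, even for general discrete series.

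Let $n$ and $m$ be the dimensions of the natural representations of $G$ and $G'$. Put
\begin{equation}\label{kappa}
\kappa=\frac{m-n+1-\epsilon}{2},\qquad
\epsilon=\begin{cases}1&\text{if $G$ is symplectic or metaplectic,}\\-1&\text{if $G$ is orthogonal.}\end{cases}
\end{equation}
Exchanging $G$ and $G'$ replaces $\kappa$ by $1-\kappa$. To describe the correspondence we may therefore assume $\kappa>0$. Call an irreducible Harish-Chandra module \emph{convergent} if all its Langlands exponents are smaller than $\kappa$. Tempered modules are convergent. Our first result (Theorem \ref{irr}) is that for convergent $\pi$,
\begin{equation}\label{i1}
\Theta_i(\pi)=0\quad(i>0),\qquad \Theta(\pi)=\theta(\pi).
\end{equation}
So $[\theta(\pi)]=\EP(\omega,\pi)$, and it remains to evaluate $\EP(\omega,\cdot)$ on standard modules. These can be written $\chi_1\rtimes\dots\rtimes\chi_l\rtimes\cL(Z,\tau)$. Here $\rtimes$ is parabolic induction, $\cL$ is cohomological induction, the $\chi_i$ are characters of $\R^\times$, $Z$ is a standard module of a unitary group, and $\tau$ is a character of the group attached to a space of dimension at most two. Our second result (Theorem \ref{char}) is that, in the convergent range,
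\begin{equation}\label{i2}
\Theta\big(\chi_1\rtimes\dots\rtimes\chi_l\rtimes\cL(Z,\tau)\big)\simeq\chi_1\rtimes\dots\rtimes\chi_l\rtimes\cL'(Z,\theta(\tau)).
\end{equation}
This gives the lifts of all tempered modules, with no regularity assumption, and the character of $\theta(\pi)$ for all convergent $\pi$.

Finally, any irreducible module is a Langlands quotient $L(\delta_1,\dots,\delta_t;\pi_0)$, where $\pi_0$ is convergent and the $\delta_i$ have exponents at least $\kappa$. Our third result (Theorem \ref{red}) is
\begin{equation}\label{i3}
\theta\big(L(\delta_1,\dots,\delta_t;\pi_0)\big)\simeq L(\delta_1,\dots,\delta_t;\theta(\pi_0)),
\end{equation}
one side being zero exactly when the other is. Together these statements determine the correspondence. When $\pi_0$ is not tempered, the answer involves Kazhdan-Lusztig multiplicities, and we do not give a closed formula for the Langlands parameter of $\theta(\pi_0)$. Other types of dual pairs are not treated.

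Section \ref{secD} introduces the Dirac operator. It is used in Section \ref{secC} to show that theta lifting commutes with cohomological induction, far outside the good range. Parabolic induction is treated in Section \ref{secP}. We prove (\ref{i1}) in Section \ref{secI}, and (\ref{i2}) and (\ref{i3}) in Section \ref{secE}. An appendix collects what we need about $\fr n$-homology.

\medskip

Proposition \ref{cancel} uses an idea from Renard's work \cite{Re} on the Euler-Poincaré pairing and the Dirac index. There, an odd operator whose square is given by Casimir elements cancels everything outside the kernel of that square. We apply this principle to the operator which Huang and Pand\v zi\'c \cite{HP} attach to the Lie superalgebra $\fr{gl}(j|m)$. The resulting vanishing statement is close to the Capelli identity, and to results of McGerty and Nevins \cite{MN} on unstable $D$-modules. Links between theta lifts and Zuckerman functors appear in \cite{WZ}. Lemma \ref{kudla} is an algebraic form of Kudla's filtration, and descent along a Witt tower is familiar from \cite{Mu,AG}. The integral in Section \ref{secI} is that of Li and He \cite{Li,He}, and we unfold it in the manner of \cite{GI}.

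\section{Theta lifts of $(\fr g,K)$-modules}

\subsection{Notation}
Let $V$ and $V'$ be the complexifications of real spaces of dimensions $n$ and $m$, with nondegenerate forms $B$ and $B'$, one symmetric and the other alternating. The groups $G$ and $G'$ are the corresponding real orthogonal group and metaplectic double cover. We define $\epsilon$ and $\kappa$ by (\ref{kappa}). For the moment $\kappa$ may have any sign. We write $\N=\{0,1,2,\dots\}$.

Fix maximal compact subgroups $K$, $K'$ and complexified Cartan decompositions $\fr g=\fr k\oplus\fr p$, $\fr g'=\fr k'\oplus\fr p'$. The Cartan involutions are conjugation by isometries $J$, $J'$ with $J^2=-\epsilon$ and $J'^2=\epsilon$.

Let $\omega=\omega(V,V')$ be the Fock module of the Weyl algebra of $V\otimes V'$. Its vacuum vector is killed by the $(-i)$-eigenspace of $J\otimes J'$. It is a $(\fr g\oplus\fr g',K\times K')$-module, normalized so that the maximal compact subgroup of the orthogonal member fixes the vacuum. On all modules for the metaplectic member, the kernel of the covering is assumed to act as it does on $\omega$.

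Given real nondegenerate subspaces $V_1\subset V$ and $V'_1\subset V'$, stable under $J$ and $J'$, we use the notation $n_1$, $G_1$, $K_1$, $G_1'$, and $\omega_1=\omega(V_1,V'_1)$. If they have the same codimension, the smaller pair has the same $\kappa$.

\subsection{The functors $\Theta_i$}
For a $(\fr g,K)$-module $\pi$ put
\[\Theta_i(\pi)=H_i(\fr g,K;\omega\otimes\pi),\qquad \Theta=\Theta_0 .\]
This is the homology of the complex $(\bigwedge^\bullet\fr p\otimes\omega\otimes\pi)^K$, and its dual is $\mathrm{Ext}^i_{\fr g,K}(\omega,\pi^\vee)$. We use the same letters for smaller pairs.

Let $\pi$ be irreducible. The following facts are known.
\begin{itemize}
\item[(H1)] $\Theta(\pi)$ has finite length. If it is not zero, it has a unique irreducible quotient $\theta(\pi)$, which determines $\pi$ \cite{Ho}. Otherwise we put $\theta(\pi)=0$.
\item[(H2)] $\theta(\pi)$ occurs only once in $\Theta(\pi)$. Indeed, the $K'$-types of minimal degree have the same multiplicity in both \cite[\S4]{Ho}.
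\item[(H3)] $\theta(\pi^h)\simeq\theta(\pi)^h$, where $h$ denotes the Hermitian dual \cite{Pr}.
\end{itemize}
If $(\fr b,C)$ is a subpair of $(\fr g,K)$ and $P_b$ are the derived functors of the induction functor $P^{\fr g,K}_{\fr b,C}$ of \cite{KV}, Shapiro's lemma gives a spectral sequence
\begin{equation}\label{shap}
\Theta_a(P_b(Y))\Longrightarrow H_{a+b}(\fr b,C;\omega\otimes Y).
\end{equation}

\subsection{Parabolic induction}\label{parind}
Let $e\in V$ be a nonzero real isotropic vector, $V_1=\langle e,Je\rangle^\perp$, and $P=GL_1G_1N$ the stabilizer of $\R e$. The square root of its modulus character is $|t|^{\rho_1}$, where $\rho_1=(n-1+\epsilon)/2=m/2-\kappa$. In the mixed model,
\begin{equation}\label{mixed}
\omega=\C[V']\,e^{-Q/2}\otimes\omega(V_1,V'),
\end{equation}
where $Q$ is the positive $K'$-invariant quadratic form defined by $J'$. The group $GL_1$ acts by $\phi(x)\mapsto\varsigma(t)|t|^{m/2}\phi(tx)$. The character $\varsigma$ is trivial if $G$ is orthogonal. Otherwise it has finite order and depends only on the Witt class of $V'$.

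The algebra $\fr n$ is an extension of $V_1$ by a central ideal $\fr z$, of dimension $1$ if $\epsilon=1$ and $0$ otherwise. At the point $x\in V'$, a vector $v\in V_1$ acts by the element $v\otimes x$ of the Weyl algebra of $V_1\otimes V'$, and a generator of $\fr z$ acts by $B'(x,x)$.

For a character $\chi=|\cdot|^s\mathrm{sgn}^a$ of $\R^\times$ put $\re\chi=\re s$. We write $\chi\rtimes\pi_1$ for normalized induction from $P$. On a metaplectic group it is understood that $\chi$ is multiplied by $\varsigma^{-1}$ if this group is the source of the lift, and by $\varsigma$ if it is the target. Induction from $P$ is an exact functor of the form $P_0$ \cite[Ch.~XI]{KV}, so (\ref{shap}) applies to it.

An essentially square integrable representation of $GL_d(\R)$, $d\le2$, has \emph{exponent} $\nu$ if its central character has absolute value $|t|^{d\nu}$. For irreducible $\pi$, let $\nu_1(\pi)\ge\nu_2(\pi)\ge\dots\ge0$ be the exponents in its Langlands data, each repeated $d$ times, and completed by zeros. They are the same for $\pi$ and $\pi^\vee$. Put $S_d(\pi)=\nu_1(\pi)+\dots+\nu_d(\pi)$. The Langlands parameter dominates all exponents of $\pi$ (\cite[IV.4]{BW}, \cite[\S6]{HS}). In our notation:
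\begin{itemize}
\item[(E)] If $\pi$ is a quotient of $\varrho\rtimes\pi_1$, where $\varrho$ and $\pi_1$ have finite length and $\varrho$ is a representation of $GL_d(\R)$ whose central character has absolute value $|t|^{c}$, then $c\le S_d(\pi)$.
\end{itemize}

Suppose $\kappa>0$. An irreducible module, for either member of the pair, is \emph{convergent} if $\nu_1<\kappa$. By the Langlands classification, every irreducible module is the unique irreducible quotient
\begin{equation}\label{split}
L(\delta_1,\dots,\delta_t;\pi_0)\quad\text{of}\quad\delta_1\times\dots\times\delta_t\rtimes\pi_0,
\end{equation}
with $\pi_0$ convergent and the $\delta_i$ essentially square integrable, of nonincreasing exponents at least $\kappa$. These data are unique up to permuting factors with equal exponents.

\subsection{Cohomological induction}\label{cohind}
Let $A\subset V$ be a $J$-stable isotropic subspace of dimension $j$. Then $V=A\oplus V_1\oplus\bar A$. The stabilizer $\fr q=\fr l\oplus\fr u$ of $A$ has Levi subgroup $L=U(A)\times G_1$, up to covering. Let $K_A$ and $K_L$ be the maximal compact subgroups of $U(A)$ and $L$. Put $S=\dim(\fr u\cap\fr k)$ and $\rho_{\fr u}=(n_1+j+\epsilon)/2$.

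The \emph{entries} of a $\fr{gl}(A)$-module are the coordinates of its generalized infinitesimal characters. We choose signs so that $A^*$ is the standard representation. Thus tensoring with $\det_A^{-1}$ adds $1$ to every entry.

If $V$ is orthogonal, let $\eta$ be the locally constant character of $G_1$ by which $K_1$ acts on $\bigwedge^S(\fr u\cap\fr k)$. Otherwise let $\eta=1$. For finite length modules $Z$ of $U(A)$, or of its double cover as the formula requires, and $\pi_1$ of $G_1$, put
\begin{equation}\label{Y}
Y=(Z\otimes\det\nolimits_A^{-\rho_{\fr u}})\boxtimes(\pi_1\otimes\eta),\qquad
\cL_b(Z,\pi_1)=\Pi_b\big(U(\fr g)\otimes_{U(\fr q)}Y\big).
\end{equation}
Here $\Pi_b$ is the derived Bernstein functor. We write $\cL=\cL_S$.

An isotropic subspace $A'\subset V'$ \emph{matches} $A$ if there is an isomorphism $x_0:A\to A'$ with $J'x_0=-ix_0J$. By Witt's theorem, the matching subspaces, if there are any, form a single closed $K'_\C$-orbit. The map $x_0$ lets us regard $Z$ as a module for $U(A')$. We define $V'_1$, $\fr q'$, $S'$, $\eta'$ and $\cL'_b$ as above.

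Throughout, an induced module of $G'$ is understood to be zero if $V'$ does not contain the subspace needed to define it.

\section{A Dirac operator for the Weil representation}\label{secD}

Let $X=\Hom(A,V')$, with coordinates $x_{\alpha k}$ relative to bases $(a_k)$ of $A$ and $(v_\alpha)$ of $V'$. Let $M$ be a module over the polynomial differential operators on $X$. The algebra $\fr{gl}(A)$ acts on $M$ by
\[E_{kl}=\sum_\alpha x_{\alpha k}\partial_{\alpha l}+\frac m2\,\delta_{kl}.\]
We assume that this makes $M$ a $(\fr{gl}(A),K_A)$-module.

\begin{defi}
The Dirac operator is the odd endomorphism $D=D^++D^-$ of $(M\otimes A)\oplus(M\otimes V')$ given by
\[D^+(f\otimes a_k)=\sum_\alpha x_{\alpha k}f\otimes v_\alpha,\qquad D^-(f\otimes v_\alpha)=\sum_l\partial_{\alpha l}f\otimes a_l .\]
\end{defi}

It commutes with $(\fr{gl}(A),K_A)$, acting trivially on $V'$. We have
\[D^-D^+(f\otimes a_k)=\sum_l\Big(E_{kl}+\frac m2\delta_{kl}\Big)f\otimes a_l .\]
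The element $\Cas=\sum E_{kl}E_{lk}$ acts on $A$ by $j$. We thus obtain an analogue of Parthasarathy's formula:
\begin{equation}\label{D2}
D^-D^+=\tfrac12\big(\Cas_{M\otimes A}-\Cas_M+m-j\big).
\end{equation}

For a $(\fr{gl}(A),K_A)$-module $Y$, write $H(Y)=H_\bullet(\fr{gl}(A),K_A;M\otimes Y)$. Put $c=(m-j+1)/2$. Let $I\subset\C[X]$ be the ideal generated by the $j\times j$ minors.

\begin{prop}\label{cancel}
Let $Y$ be killed by an ideal of finite codimension in the center of $U(\fr{gl}(A))$.

{\rm(i)} If $Y'$ is a direct summand of $A\otimes Y$ with no entry equal to $-c$, then $D^+$ induces an injection $H(Y')\to H(Y)\otimes V'$.

{\rm(ii)} If every element of $M$ is killed by a power of $I$, and no entry of $Y$ lies in $-c-\N$, then $H(Y)=0$.
\end{prop}

\begin{proof}
(i) By Wigner's lemma, the Casimir elements of the two factors of a tensor product induce the same endomorphism of its homology. Apply this to $(M\otimes A)\otimes Y$ and to $M\otimes(A\otimes Y)$. By (\ref{D2}), $D^-D^+$ acts on $H(A\otimes Y)$ through the endomorphism
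\[T=\tfrac12\big(\Cas_Y-\Cas_{A\otimes Y}+m-j\big)\]
of $A\otimes Y$. By Kostant's theorem on tensor products, an infinitesimal character of $A\otimes Y$ arises from one of $Y$ by lowering an entry $y+1$ to $y$. On the corresponding component, $T$ has the single eigenvalue $y+c$. So $T$ is invertible on the sum $Y''$ of the primary components having no entry $-c$. Hence $D^+$ is injective on $H(Y'')$, of which $H(Y')$ is a direct summand.

(ii) Put $Y_d=Y\otimes\det_A^{-d}$. For $1\le i\le j$, the module $\bigwedge^iA\otimes Y_1$ is a direct summand of $A\otimes\bigwedge^{i-1}A\otimes Y_1$. Its entries have the form $y$ or $y+1$ with $y$ an entry of $Y$, so none is $-c$. Applying (i) $j$ times, we get an injection
\[H(Y)=H\big({\textstyle\bigwedge^j}A\otimes Y_1\big)\longrightarrow H(Y_1)\otimes V'^{\otimes j}.\]
Its components are multiplication by the $j\times j$ minors. The hypothesis on entries passes to every $Y_d$. So, for every $d$, a nonzero class in $H(Y)$ has nonzero image in $H(Y_d)$ under some product of $d$ minors. But every cycle is killed by $I^d$ for large $d$.
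\end{proof}

\section{Theta lifts and cohomological induction}\label{secC}

We use the duality theorem of \cite{HMSW}, which is extended to arbitrary inducing modules in \cite{Os}. We need the following form of it. Let $y_0$ be the point $A'$ of the isotropic Grassmannian, and $O=K'_\C\,y_0$, an orbit of dimension $S'$. Let $\mathcal F$ be a $K'_\C$-equivariant quasi-coherent sheaf with a compatible action of $\fr g'$, supported on $O$. Suppose that its local cohomology $H^{S'}_{y_0}(\mathcal F)$ is $U(\fr g')\otimes_{U(\fr q')}Y'$, so that $\mathcal F$ is the localization of this module. Then
\begin{equation}\label{dual}
H^i(\mathcal F)\simeq\Pi_{S'-i}\big(U(\fr g')\otimes_{U(\fr q')}Y'\big)\qquad(i\in\mathbb Z)
\end{equation}
as $(\fr g',K')$-modules.

\begin{thm}\label{coh}
Suppose that no entry of $Z$ lies in $-\kappa-\N$, that $\Theta_i(\pi_1)=0$ for $i>0$, and that $\cL_b(Z,\pi_1)=0$ for $b\ne S$. Then
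\[\Theta(\cL(Z,\pi_1))\simeq\cL'(Z,\Theta(\pi_1)),\qquad\Theta_i(\cL(Z,\pi_1))=0\quad(i>0),\]
and $\cL'_b(Z,\Theta(\pi_1))=0$ for $b\ne S'$.
\end{thm}

\begin{proof}
With $Y$ as in (\ref{Y}), (\ref{shap}) gives
\begin{equation}\label{start}
\Theta_i(\cL(Z,\pi_1))=H_{S+i}(\fr q,K_L;\omega\otimes Y)\qquad(i\in\mathbb Z).
\end{equation}
The subspace $A\otimes V'$ generates a copy of $\C[X]$ in the Weyl algebra. We have $\omega=\delta_{X_0}\otimes\omega(V_1,V')$, where $\delta_{X_0}$ is the $D$-module of delta functions along the linear subspace
\[X_0=\{x\in X\mid J'x=-ixJ\}.\]
The algebra $\fr u$ acts $\C[X]$-linearly. Its central ideal $\fr z$, equal to $S^2A$ or $\bigwedge^2A$, acts by the matrix entries of the form $x^*B'$. An element $a\otimes v$ of the complement $A\otimes V_1$ acts at the point $x$ by $v\otimes x(a)$.

\smallskip
\emph{Step 1: the non-injective maps do not contribute.} Let $M$ be one of the local cohomology modules $H^i_I(\omega)$. Filter the standard complex of $H_\bullet(\fr q,K_L;M\otimes Y)$ with respect to the subalgebra $\fr{gl}(A)$. The first page consists of the $K_1$-invariants in $H(\bigwedge\fr u\otimes\bigwedge\fr p_1\otimes Y)$.

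A weight of $\bigwedge\fr u$ lowers each entry by an integer between $0$ and $2\rho_{\fr u}$. So the entries occurring here lie in $\lambda-\rho_{\fr u}+\N$, with $\lambda$ an entry of $Z$. Since $\rho_{\fr u}-c=-\kappa$, none lies in $-c-\N$. Proposition \ref{cancel} gives $H_\bullet(\fr q,K_L;M\otimes Y)=0$.

Let $X_{\mathrm{inj}}\subset X$ be the set of injective maps. Let $p:X_{\mathrm{inj}}\to\Gr$ be the affine morphism $x\mapsto x(A)$ to the Grassmannian of $j$-planes in $V'$. Regard $\omega$ as a sheaf on $X$, and consider the complex
\[\mathcal K=\Big({\textstyle\bigwedge^\bullet}(\fr q/\fr k_L)\otimes p_*(\omega|_{X_{\mathrm{inj}}})\otimes Y\Big)^{K_L}.\]
Its differential is $\mathcal O_{\Gr}$-linear and commutes with $(\fr g',K')$. The augmented \v Cech complex of $\omega$ defined by the minors is a complex of $(\fr q,K_L)$-modules with cohomology $H^\bullet_I(\omega)$. The vanishing just proved therefore shows that the natural map
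\begin{equation}\label{hyper}
H_b(\fr q,K_L;\omega\otimes Y)\longrightarrow\mathbb H^{-b}(\Gr,\mathcal K)
\end{equation}
is an isomorphism.

The homology sheaves $\mathcal H_b$ of $\mathcal K$ are supported on the image of $X_0\cap X_{\mathrm{inj}}$. The action of $\fr z$ shows that they are also supported on the isotropic subspaces. So they are supported on the set $O$ of subspaces matching $A$. If $O$ is empty, we are done.

\smallskip
\emph{Step 2: local cohomology at $y_0=A'\in O$.} Put $F=p^{-1}(y_0)\simeq GL(A)$ and $F_0=F\cap X_0\simeq K_{A,\C}$. The codimension of $F_0$ in $X_0$ is $r=S'+\dim(\fr z\cap\fr p)$. Hence $R\Gamma_{y_0}\mathcal K$ is the standard complex of $(\fr q,K_L)$ with coefficients in $\delta_{F_0}\otimes\omega(V_1,V')\otimes Y$, with homological degrees lowered by $r$. We compute its homology in three stages.

The map $x\mapsto x^*B'$ is a submersion on $X_{\mathrm{inj}}$, and its zero fiber $X^\circ$ contains $F_0$. So the $\fr z$-homology of $\delta_{F_0}$ lies in the top degree $\dim\fr z$. It is the module of delta functions along $F_0$ in $X^\circ$, tensored with a line.

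Next, filter this module by order. On the graded pieces, $A\otimes V_1$ acts through the isotropic subspace $V_1\otimes A'$. This subspace is spanned by creation and annihilation operators, the latter being $S-\dim(\fr z\cap\fr k)$ in number. Its homology in $\omega(V_1,V')$ lies in that degree, and equals $\omega_1$ tensored with the top exterior power of the space of annihilation operators.

The $\fr u$-homology is thus a single module $\mathcal M$. Let $\mathcal M_0$ be the part killed by the ideal of $y_0$. It is stable under $\fr q'$, and $\fr u'$ acts on it by zero. Since $\fr g'/\fr q'$ is the tangent space of the isotropic Grassmannian, the order filtration shows that $\mathcal M=U(\fr g')\otimes_{U(\fr q')}\mathcal M_0$.

Finally, up to a character, $\mathcal M_0$ is the tensor product of $\omega_1$ with the delta functions along $F_0$ in $F$. The latter form the Hecke algebra of $(\fr{gl}(A),K_A)$, as a bimodule. Using $\Theta_i(\pi_1)=0$ for $i>0$, we see that $H_\bullet(\fr l,K_L;\mathcal M_0\otimes Y)$ lies in degree $0$ and equals $Z\boxtimes\Theta(\pi_1)$, once the characters are accounted for.

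Let us list these characters. The diagonal copy of $\fr{gl}(A)$ in $\fr{gl}(A)\oplus\fr{gl}(A')$ acts by the trace multiplied by
\[\frac m2-m+(j+\epsilon)+\frac{n_1}2=\rho_{\fr u}-\rho_{\fr u'}.\]
The four terms come from the constant in $E_{kl}$, the delta function, $\bigwedge^{\mathrm{top}}\fr z$, and the homology of $V_1\otimes A'$. If $V$ is orthogonal, $K_1$ acts by $\eta$ on the top exterior power of the annihilation operators, which cancels the $\eta$ in $Y$. If $V'$ is orthogonal, $K'_1$ acts by $\eta'$ on the determinant of the normal space of $F_0$ in $X_0$.

We conclude that $R\Gamma_{y_0}\mathcal K$ has homology only in degree $\dim\fr z+S-\dim(\fr z\cap\fr k)-r=S-S'$, and that this homology is
\[U(\fr g')\otimes_{U(\fr q')}Y',\qquad Y'=(Z\otimes\det\nolimits_{A'}^{-\rho_{\fr u'}})\boxtimes(\Theta(\pi_1)\otimes\eta').\]

\smallskip
\emph{Step 3: conclusion.} An equivariant sheaf supported on $O$ has an exhaustive filtration whose quotients are homogeneous bundles on $O$. Its local cohomology at $y_0$ therefore lies in degree $S'$, and vanishes only if the sheaf does. By Step 2, $\mathcal H_b=0$ for $b\ne S$, and $\mathcal H_S$ is a sheaf on the isotropic Grassmannian to which (\ref{dual}) applies. With (\ref{start}) and (\ref{hyper}) this gives, for all $i\in\mathbb Z$,
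\[\Theta_i(\cL(Z,\pi_1))\simeq H^{-i}(\mathcal H_S)\simeq\cL'_{S'+i}(Z,\Theta(\pi_1)).\]
The first term vanishes for $i<0$ and the second for $i>0$.
\end{proof}

\section{Theta lifts and parabolic induction}\label{secP}

For $j=1$, the operator (\ref{D2}) is the Euler operator plus a constant. Its kernel is also the only obstruction for a real parabolic subgroup. Call $\chi$ \emph{exceptional} if $\chi(t)=|t|^{-\kappa}t^{-d}$ for some $d\in\N$. With the notation of \S\ref{parind} and $\fr a=\fr{gl}_1$, let $\mathcal C(\chi)$ be the standard complex computing
\[H_\bullet\big(\fr a\oplus\fr n,\{\pm1\};\,\omega\otimes\chi|\cdot|^{-\rho_1}\big).\]
It is a complex of $(\fr g_1\oplus\fr g',K_1\times K')$-modules.

\begin{lemma}\label{kudla}
{\rm(i)} If $\chi$ is not exceptional, the homology of $\mathcal C(\chi)$ is $\chi\rtimes\omega_1$ in degree $0$, and zero in other degrees. The induction is on the side of $G'$.

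{\rm(ii)} If $\chi=|\cdot|^{-\kappa}$, then $\mathcal C(\chi)$ has a subcomplex with the homology described in {\rm(i)}. The quotient is $\omega(V_1,V')$ in degrees $0$ and $1$, with zero differential.
\end{lemma}

\begin{proof}
Remove the Gaussian from (\ref{mixed}). The complex of $\fr n$-homology becomes
\[C={\textstyle\bigwedge}\fr n\otimes\C[V']\otimes\omega(V_1,V')=\bigoplus_{d\ge0}C_d,\]
where the coordinates on $V'$ and the elements of $V_1\subset\fr n$ have weight $1$, and $\fr z$ has weight $2$. The differential preserves weights. Write $\chi=|\cdot|^s\mathrm{sgn}^a$. Then $\mathcal C(\chi)$ is the cone of the operator
\[f\longmapsto(d+s+\kappa)f-Qf\qquad(f\in C_d)\]
on $C^{(a)}=\bigoplus_{d\equiv a\ (2)}C_d$.

In case (i) the scalars $d+s+\kappa$ are nonzero, so this operator is injective. Choose $\gamma_d\ne0$ with $\gamma_{d+2}=(d+s+\kappa)\gamma_d$. Multiplication by $\gamma_d$ on $C_d$ identifies the cokernel with $C^{(a)}/(Q-1)C^{(a)}$. So we must compute $\fr n$-homology over the quadric $Q=1$.

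Taking $\fr z$-homology restricts us to $\Sigma=\{x\mid Q(x)=1,\ B'(x,x)=0\}$, with no higher homology. If the real space underlying $V'$ is anisotropic, $\Sigma$ is empty. Otherwise it is the $K'_\C$-orbit of a real vector $e'$. At $e'$, the space $V_1$ acts on $\omega(V_1,V')\simeq\C[V_1]\otimes\omega_1$ by multiplication by the coordinates. Its homology is $\omega_1$, in degree $0$. By homogeneity, the homology of $\mathcal C(\chi)$ lies in degree $0$, and evaluation at $e'$ identifies it with $\chi\rtimes\omega_1$ as a $K'$-module.

This evaluation is obtained by restricting to the line $\R e'$, projecting to $\omega_1$, and applying the homogeneous functional $t^de^{-t^2/2}\mapsto\gamma_d$. It is therefore equivariant for the stabilizer of $\R e'$ in $G'$. The unipotent radical acts trivially on the target, and $GL_1$ acts by $\chi|\cdot|^{\kappa+n_1/2}$. Since $\kappa+n_1/2=\rho'_1$, Frobenius reciprocity shows that the identification is $\fr g'$-linear. This proves (i).

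In case (ii), only the scalar with $d=0$ vanishes. The part of positive weight is a subcomplex, stable under $\fr g_1\oplus\fr g'$, and the quotient is as stated. The preceding argument applies to this subcomplex. It has the same quotient by $Q-1$ as $C^{(0)}$, because $Q-1$ is invertible on $C/C_{>0}$.
\end{proof}

Tensoring with $\pi_1$ and taking $(\fr g_1,K_1)$-homology, we deduce from (\ref{shap}):

\begin{cor}\label{par}
If $\chi$ is not exceptional, then $\Theta_i(\chi\rtimes\pi_1)\simeq\chi\rtimes\Theta_i(\pi_1)$ for all $i$.
\end{cor}

\emph{From now on, $\kappa>0$.} Let $\delta$ be an essentially square integrable representation of $GL_2(\R)$ of exponent $\nu\ge\kappa$. It is a quotient of a principal series $I(\delta)=\chi_-\times\chi_+$ with $\re\chi_+>\nu$. The kernel is finite dimensional, and is a quotient of $\chi_+\times\chi_-$. The character $\chi_+$ is not exceptional. Since $\delta\simeq\delta\otimes\mathrm{sgn}$, we may twist both characters by $\mathrm{sgn}$, and so arrange that $\chi_-$ is not exceptional either. If $\delta$ is a character of $\R^\times$ of exponent at least $\kappa$, put $I(\delta)=\delta$. For data as in (\ref{split}), Corollary \ref{par} gives
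\begin{equation}\label{PS}
\Theta\big(I(\delta_1)\times\dots\times I(\delta_t)\rtimes\pi_0\big)\simeq I(\delta_1)\times\dots\times I(\delta_t)\rtimes\Theta(\pi_0).
\end{equation}

\begin{prop}\label{expo}
Let $\pi=L(\delta_1,\dots,\delta_t;\pi_0)$ and suppose $\sigma=\theta(\pi)\ne0$. Then $\pi$ and $\sigma$ have the same exponents $\nu_i\ge\kappa$. In particular, $\sigma$ is convergent if $\pi$ is. Moreover, $\sigma$ is a quotient of $\delta_1\times\dots\times\delta_t\rtimes\sigma_0$ for some composition factor $\sigma_0$ of $\Theta(\pi_0)$.
\end{prop}

\begin{proof}
Since $\Theta$ is right exact, (\ref{PS}) shows that $\sigma$ is a quotient of some $\varrho_1\times\dots\times\varrho_t\rtimes\sigma_0$, with $\varrho_i$ a composition factor of $I(\delta_i)$. Let $d(\pi)$ be the number of indices with $\nu_i(\pi)\ge\kappa$. By (E), $S_d(\sigma)\ge S_d(\pi)$ whenever $d$ is the total size of $\delta_1,\dots,\delta_i$ for some $i$. Between two such values $S_d(\pi)$ is linear in $d$, and $S_d(\sigma)$ is concave. So the inequality holds for all $d\le d(\pi)$.

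For the pair $(G',G)$, whose constant is $1-\kappa$, characters with $\re\chi\ge\kappa$ are again not exceptional. The same argument, applied to $\pi^\vee=\theta(\sigma^\vee)$, gives $S_d(\pi)\ge S_d(\sigma)$ for $d\le d(\sigma)$. Thus the exponents agree up to $\min(d(\pi),d(\sigma))$. The inequality at the next index forces $d(\pi)=d(\sigma)$.

Suppose $\varrho_i\ne\delta_i$, and let $d$ be the total size of $\delta_1,\dots,\delta_{i-1}$. Then $\varrho_i$ is a quotient of $\chi_+\times\chi_-$. By (E), $S_{d+1}(\sigma)\ge S_d(\pi)+\re\chi_+>S_{d+1}(\pi)$, a contradiction.
\end{proof}

\section{Vanishing and irreducibility in the convergent range}\label{secI}

We first treat the case where $V'$ is very large, and then remove hyperbolic planes one at a time.

\begin{prop}\label{large}
Let $\pi$ be irreducible, with infinitesimal character $(\lambda_i)$ satisfying $|\re\lambda_i|<\kappa$ for all $i$. Then $\Theta_i(\pi)=0$ for $i>0$, and $\Theta(\pi)=\theta(\pi)$.
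\end{prop}

\begin{proof}
By Casselman's theorem, $\pi$ embeds in a principal series $I=\chi_1\rtimes\dots\rtimes\chi_l\rtimes\tau$, where $\tau$ is a representation of a compact group. We have $|\re\chi_i|<\kappa$, so $\Theta_i(I)=0$ for $i>0$ by Corollary \ref{par}. Hence $\Theta_i(\pi)$ is a quotient of $\Theta_{i+1}(I/\pi)$ for $i>0$. All composition factors of $I$ satisfy the hypothesis, and $\Theta_i=0$ for $i>\dim\fr p$. Descending induction on $i$ gives the vanishing. In particular, $\Theta(\pi)$ embeds in $\Theta(I)$.

For $\varpi=\pi$ or $I$, define an invariant sesquilinear pairing between $\Theta(\varpi)$ and $\Theta(\varpi^h)$ by
\[\beta_\varpi(\phi\otimes v,\phi'\otimes v')=\int_G\langle\omega(g)\phi,\phi'\rangle\,\langle\varpi(g)v,v'\rangle\,dg .\]
On the positive chamber, with coordinates $t_i\ge1$, the coefficients of $\omega$ are $O(\prod t_i^{-m/2})$. Those of $I$ are dominated by the spherical function with parameter $(\re\chi_i)$. The integral therefore converges absolutely, and it still does when the coefficient of $I$ is written as an integral over $K$.

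We claim that $\beta_I$ has zero left kernel. For a compact group this is clear. Otherwise write $I=\chi\rtimes I_1$, and assume the claim for $I_1$. Under (\ref{shap}), the class of $\phi\otimes f$ is represented by $\xi=\int_K\omega(k)\phi\otimes f(k)\,dk$ in $\omega\otimes I_1$. The decomposition $G=PK$ gives, up to a positive constant,
\[\beta_I(\xi,\xi')=\int_{G_1}\int_{\R^\times}\int_N\big\langle(\omega(utg_1)\otimes I_1(g_1))\xi,\xi'\big\rangle\,\chi(t)|t|^{-\rho_1}\,du\,d^\times t\,dg_1 .\]

We compute the integral over $N$ in the model (\ref{mixed}), by Fourier inversion. Let $\Sigma_\R$ be the set of real points of $\Sigma$. For $x\in\Sigma_\R$, let $r_x$ be the projection of $\omega(V_1,V')$ to its coinvariants under $V_1\otimes x$, a copy of $\omega_1$. Integration over $\fr z$ restricts to the real null cone. At the point $yx$ of this cone, integration over $V_1$ gives $|y|^{-n_1}\langle r_x\,\cdot\,,r_x\,\cdot\,\rangle$. The resulting radial measure is $|y|^{2\kappa}d^\times y$. It is integrable at $0$, so the inversion is legitimate. After the change of variable $t\mapsto t/y$ we find, again up to a positive constant,
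\[\beta_I(\xi,\xi')=\int_{\Sigma_\R}\beta_{I_1}\big(T_\chi\xi(x),T_{\bar\chi^{-1}}\xi'(x)\big)\,dx,\qquad
T_\chi\xi(x)=\int_{\R^\times}r_x\xi(tx)\,\chi(t)|t|^\kappa\,d^\times t .\]
By the functional equation of the Gamma function, $T_\chi$ induces the isomorphism $\Theta(I)\simeq\chi\rtimes\Theta(I_1)$ constructed in Lemma \ref{kudla}. The same holds for $I^h$. So $\beta_I$ is the pairing induced from $\beta_{I_1}$, and the claim follows.

The pairings are compatible with $\pi\to I$ and $I^h\to\pi^h$. Hence $\beta_\pi$ embeds $\Theta(\pi)$ in $\Theta(\pi^h)^h$. Suppose $\Theta(\pi)\ne0$. By (H1) and (H3), the only irreducible submodule of $\Theta(\pi^h)^h$ is $\theta(\pi)$. So $\theta(\pi)$ is both a submodule and a quotient of $\Theta(\pi)$. By (H2) it is a direct summand, and by (H1) it is all of $\Theta(\pi)$.
\end{proof}

\begin{thm}\label{irr}
If $\pi$ is irreducible and convergent, then $\Theta_i(\pi)=0$ for $i>0$, and $\Theta(\pi)$ is irreducible or zero.
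\end{thm}

\begin{proof}
Let $V''$ be the sum of $V'$ and a hyperbolic plane, and write $\Theta''_i$ for the lifts to its group $G''$. Passing to $V''$ increases $\kappa$ by $1$. After finitely many such steps Proposition \ref{large} applies to $\pi$. By descending induction, we may thus assume that $\Theta''_i(\pi)=0$ for $i>0$ and that $\sigma=\Theta''(\pi)$ is irreducible or zero.

Apply Lemma \ref{kudla} to the pair $(G'',G)$ and the parabolic subgroup $GL_1G'N''$ of $G''$. The constant of this pair is $-\kappa$, so its exceptional characters are the $|t|^\kappa t^{-d}$. Tensor $\mathcal C(\chi)$ with $\pi$ and take $(\fr g,K)$-homology. By the induction hypothesis, the result is
\[\mathbf H_\bullet(\chi)=H_\bullet\big(\fr a\oplus\fr n'',\{\pm1\};\,\sigma\otimes\chi|\cdot|^{-\rho''_1}\big).\]

Suppose $\re\chi\ge\kappa$. By Shapiro's lemma, the induced module $\chi\rtimes\omega(V_1,V')$ of Lemma \ref{kudla} contributes only if $H_\bullet(\fr n,\pi)$ has a weight of real part $-\re\chi$. (Weights are normalized as in the appendix.) Lemma \ref{A1} excludes this. Hence
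\begin{equation}\label{tower}
\mathbf H_\bullet(\chi)=0\quad\text{if }\re\chi>\kappa,\qquad\mathbf H_i(|\cdot|^\kappa)\simeq\Theta_i(\pi)\oplus\Theta_{i-1}(\pi).
\end{equation}

By the first statement, $H_0(\fr n'',\sigma)$ has no weight of real part less than $-\kappa$. By (N1) of the appendix, the weight $|\cdot|^{-\kappa}$ does not occur in $H_q(\fr n'',\sigma)$ for $q>0$. Let $W$ be its generalized weight space in $H_0(\fr n'',\sigma)$. Then $\mathbf H_\bullet(|\cdot|^\kappa)$ is the homology of the one-dimensional algebra $\fr a$ in a twist of $W$, and so vanishes in degrees at least $2$. By (\ref{tower}), $\Theta_i(\pi)=0$ for $i>0$, and $\Theta(\pi)$ is a quotient of $W$.

Suppose $\Theta(\pi)\ne0$. Frobenius reciprocity embeds $\sigma$ in $|\cdot|^{-\kappa}\rtimes\theta(\pi)$. By Proposition \ref{expo}, $\theta(\pi)$ is convergent. Lemma \ref{A2} then shows that $W$ is irreducible, and so is $\Theta(\pi)$.
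\end{proof}

\section{Euler-Poincaré characteristic and the explicit correspondence}\label{secE}

Let us put standard modules in a form suited to Theorem \ref{coh} and Corollary \ref{par}. A Cartan subgroup of a special orthogonal or metaplectic group is, up to covering, a product of factors $\R^\times$, $\C^\times$ and $U(1)$. A parameter gives characters $\chi_1,\dots,\chi_l$ of the factors $\R^\times$. The other factors form a Cartan subgroup of a group $U(A)$. We choose $A$ so that their discrete parameters are nonnegative and the imaginary roots of $\fr u$ are compatible with the chamber of the parameter.

The comparison of cohomological and real induction (\cite[Ch.~XI]{KV}, \cite[\S8.2]{Vo}) shows that the standard module has the same composition factors as
\begin{equation}\label{std}
\chi_1\rtimes\dots\rtimes\chi_l\rtimes\cL(Z,\tau),
\end{equation}
where $Z$ is a standard module of $U(A)$ and $\cL_b(Z,\tau)=0$ for $b\ne S$. Here $\tau$ is a character of the group of the remaining space $V_0$, which has dimension at most $1$. A factor $U(1)$ gives an entry $\lambda\ge0$ of $Z$. A factor $\C^\times$ gives two entries $\lambda\pm\nu$, where $\lambda\ge0$ and $|\re\nu|$ is its Langlands exponent.

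For the full orthogonal group there are three cases. If $n$ is odd, the two extensions correspond to the two characters $\tau$ of $O(1)$. If $n$ is even and the parameter is not fixed by the outer automorphism, then (\ref{std}) with $V_0=0$ is the module induced from the special orthogonal group. If the parameter is fixed, some factor $U(1)$ or $\R^\times$ carries a character equal to its inverse. We then take for $V_0$ the plane of such a factor, choosing the last compact one if there is one, and for $\tau$ either extension of this character to $O(V_0)$.

In this way each irreducible $\pi$ occurs once in a module $X(\pi)$ of the form (\ref{std}), whose other composition factors have strictly smaller exponents in the dominance order. If $\pi$ is tempered, then $X(\pi)=\pi$ (\cite{KZ}; see \cite{AB,Pa} for the groups considered here). If $\pi$ is convergent, so are all composition factors of $X(\pi)$, and
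\begin{equation}\label{KL}
[\pi]=\sum_{\pi'\ \mathrm{convergent}}m(\pi',\pi)\,[X(\pi')].
\end{equation}
The integers $m(\pi',\pi)$ depend only on $G$. They are the Kazhdan-Lusztig multiplicities studied in \cite{Vo2,RT,LV}.

The lift $\theta(\tau)$ is classical. It is the trivial character if $V_0=0$, and a half of the oscillator representation if $V_0$ is a line. If $V_0$ is a definite plane, it is given by \cite{KaV}. If $V_0$ is a hyperbolic plane, Corollary \ref{par} shows that it is a direct summand of $\chi\rtimes1$, with $\chi=\tau|_{\R^\times}$.

Now let $\pi$ be convergent. The characters $\chi_i$ and the entries of $Z$ have real part greater than $-\kappa$. Also, Theorem \ref{irr} applies to $\tau$. So Corollary \ref{par} and Theorem \ref{coh} compute $\Theta_\bullet(X(\pi))$. Moreover $\EP(\omega,\cdot)$ is additive, and $\EP(\omega,\pi)=[\theta(\pi)]$ by Theorem \ref{irr}. This proves the following.

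\begin{thm}\label{char}
Let $\pi$ be irreducible and convergent, and write $X(\pi)$ as in {\rm(\ref{std})}. Then
\[\Theta(X(\pi))\simeq X'(\pi):=\chi_1\rtimes\dots\rtimes\chi_l\rtimes\cL'(Z,\theta(\tau)),\]
and, with the multiplicities of {\rm(\ref{KL})},
\[[\theta(\pi)]=\EP(\omega,\pi)=\sum_{\pi'}m(\pi',\pi)\,[X'(\pi')].\]
If $\pi$ is tempered, then $\Theta(\pi)=\theta(\pi)\simeq X'(\pi)$.
\end{thm}

By Theorem \ref{coh}, $\cL'_b(Z,\theta(\tau))$ vanishes for $b\ne S'$. So the character of $X'(\pi)$ is given by the usual formulas for induced characters.

\begin{example}
Let $\pi$ be a discrete series or a limit of discrete series of $Mp(2j,\R)$, and let $G'=O(p,q)$ with $p+q>2j$. By induction in stages, $\Theta(\pi)$ is cohomologically induced from a character of a Levi subgroup $U(1)^j\times O(p-2a,q-2b)$. The pair $(a,b)$, with $a+b=j$, is determined by the chamber of $\pi$. For sufficiently regular $\pi$, this is the module found by Li \cite{Li}. In general it lies only in the weakly fair range, and Theorem \ref{irr} shows that it is still irreducible or zero.
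\end{example}

It remains to remove the convergence assumption.

\begin{thm}\label{red}
Let $\pi=L(\delta_1,\dots,\delta_t;\pi_0)$ be any irreducible module, written as in {\rm(\ref{split})}, and let $d$ be the total size of the $\delta_i$. Then $\theta(\pi)\ne0$ if and only if the real space underlying $V'$ contains $d$ orthogonal hyperbolic planes and the lift $\theta(\pi_0)$ to their orthogonal complement is not zero. In that case
\[\theta(\pi)\simeq L(\delta_1,\dots,\delta_t;\theta(\pi_0)).\]
\end{thm}

\begin{proof}
Suppose $\theta(\pi)\ne0$. By Proposition \ref{expo} and Theorem \ref{irr}, $\theta(\pi)$ is a quotient of $\delta_1\times\dots\times\delta_t\rtimes\theta(\pi_0)$, and $\theta(\pi_0)$ is convergent. This gives the formula.

Conversely, suppose $\theta(\pi_0)\ne0$, and put $\sigma=L(\delta_1,\dots,\delta_t;\theta(\pi_0))$. It is a quotient of the right side of (\ref{PS}). Since $\Theta$ is right exact, $\sigma=\theta(\tilde\pi)$ for some irreducible $\tilde\pi=L(\tilde\delta_1,\dots;\tilde\pi_0)$. Apply the first part to $\tilde\pi$. Uniqueness of Langlands data shows that the $\tilde\delta_i$ are the $\delta_i$, and that $\theta(\tilde\pi_0)\simeq\theta(\pi_0)$. By (H1), $\tilde\pi_0\simeq\pi_0$. Hence $\tilde\pi\simeq\pi$.
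\end{proof}

\section{Appendix: $\fr n$-homology}

Let $G$ be any real orthogonal or metaplectic group, $P=GL_1G_1N$ as in \S\ref{parind}, and $\kappa>0$. For $\pi$ of finite length, the modules $H_q(\fr n,\pi)$ have finite length over the Levi factor. Their \emph{weights} are the characters of $GL_1$ occurring in $H_q(\fr n,\pi)\otimes|t|^{-\rho_1}$. We use two results of Hecht and Schmid \cite[\S\S2--3]{HS}. For an orthogonal group we apply them to the special orthogonal subgroup.
\begin{itemize}
\item[(N1)] If $\chi$ is a weight of $H_q(\fr n,\pi)$ with $q>0$, then $H_0(\fr n,\pi)$ has a weight of real part less than $\re\chi$.
\item[(N2)] Normalize characters by the square root of the absolute value of the Weyl discriminant. For regular $g_1\in G_1$ and $|t|$ small, the character of $\pi$ at $tg_1$ equals that of $\sum_q(-1)^qH_q(\fr n,\pi)\otimes|t|^{-\rho_1}$.
\end{itemize}

\begin{lemma}\label{A1}
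If $\pi$ is irreducible and $\nu_1(\pi)<\kappa$, all weights of $H_\bullet(\fr n,\pi)$ have real part greater than $-\kappa$.
\end{lemma}

\begin{proof}
A weight $\chi$ of $H_0$ gives an embedding of $\pi$ in some $\chi\rtimes\pi_1$. Applying (E) to $\pi^\vee$, we get $-\re\chi\le\nu_1(\pi)$. For the higher homology, use (N1).
\end{proof}

\begin{lemma}\label{A2}
Let $\pi_1$ be irreducible with $\nu_1(\pi_1)<\kappa$, and let $\pi$ be a submodule of $I=|\cdot|^{-\kappa}\rtimes\pi_1$. Then the part of $H_0(\fr n,\pi)$ with weights of real part $-\kappa$ embeds in $\pi_1$.
\end{lemma}

\begin{proof}
By the induced character formula, the normalized character of $I$ at $tg_1$ is a sum over the real eigenvalues $u$ of $tg_1$. The term of $u$ is $|u|^{-\kappa}$ times the normalized character of $\pi_1$ at the element obtained by removing the eigenvalues $u^{\pm1}$.

The eigenvalue $t$ contributes $|\cdot|^{-\kappa}\otimes\pi_1$. The eigenvalue $t^{-1}$ contributes a weight of real part $\kappa$. By (N2) and Lemma \ref{A1} for $\pi_1$, the other eigenvalues contribute only weights of real part greater than $-\kappa$. By (N2) for $I$, the part of $\sum(-1)^qH_q(\fr n,I)$ with weights of real part at most $-\kappa$ therefore has the character of $|\cdot|^{-\kappa}\otimes\pi_1$.

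By (N1), the weights of $H_0(\fr n,I)$ of smallest real part do not cancel in this sum. That real part is thus $-\kappa$, and evaluation at the identity maps the corresponding part of $H_0(\fr n,I)$ isomorphically onto $\pi_1$.

The weights of $H_0(\fr n,I/\pi)$ also have real part at least $-\kappa$. By (N1), $H_1(\fr n,I/\pi)$ has no weight of real part $-\kappa$. The long exact sequence gives the embedding.
\end{proof}

\end{document}
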